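\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}\newcommand{\B}{\mathbb B}\newcommand{\TK}{\mathbb T_K}
\newcommand{\Ec}{\mathcal E}\newcommand{\Cc}{\mathcal C}\newcommand{\Sc}{\mathcal S}
\newcommand{\Oc}{\mathcal O}\newcommand{\Tc}{\mathcal T}\newcommand{\Rc}{\mathcal R}
\newcommand{\pf}{\mathfrak p}\newcommand{\qf}{\mathfrak q}
\newcommand{\ind}{\mathbf 1}\newcommand{\ebf}{\mathbf e}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}\DeclareMathOperator{\Per}{Per}

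\title[Large power loss for Mizohata--Takeuchi and Stein estimates]{Large power loss for the local Mizohata--Takeuchi and Stein estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that on a $C^{2,\beta}$ hypersurface whose second fundamental form has rank $n\ge1$ at some point, the local Mizohata--Takeuchi estimate fails by a factor $R^{\gamma_n\beta/(2+\beta)}$, where $\gamma_n\ge1/200$ and $\gamma_n\to1$. For $C^3$ hypersurfaces this raises the known exponent from $10^{-5}$ to $1/600$ in every dimension, and to $1/3-o(1)$ in large rank. When only normal lines are counted, as in Stein's conjecture, we obtain the loss $R^{1-O((\log d)^2/d)}$ for the $d$-dimensional paraboloid and sphere. This nearly matches the upper bound $R^{1-2/(d+2)+\varepsilon}$ of Carbery, Iliopoulou and Wang.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
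\tableofcontents

\section{Introduction}

\noindent\textbf{Background.} A wave with frequencies on a hypersurface travels along the normals to that hypersurface. The conjectures of Mizohata--Takeuchi and of Stein predict that such a wave cannot concentrate on a set which is thin along lines; see \cite{Stein,BRV,CIW} for their history.

Let $\Sigma\subseteq\R^{d+1}$ be a $C^2$ hypersurface with unit normal $\nu$, and put $e(s)=e^{2\pi is}$. For $f\in L^2(\Sigma)$, a weight $w\ge0$ and a unit vector $\omega$, write
\[
\Ec_\Sigma f(x,t)=\int_\Sigma f(\xi)e(\xi\cdot(x,t))\dd\sigma(\xi),\qquad
Xw(\omega)=\sup_{v\in\R^{d+1}}\int_\R w(v+\lambda\omega)\dd\lambda .
\]
Let $\Cc_\Sigma(R)$ and $\Sc_\Sigma(R)$ be the least constants such that
\begin{align*}
\int|\Ec_\Sigma f|^2w&\le \Cc_\Sigma(R)\,\|f\|_2^2\,\sup_{\omega\in\mathbb S^d}Xw(\omega),\\
\int|\Ec_\Sigma f|^2w&\le \Sc_\Sigma(R)\,\|f\|_2^2\sup_{\xi\in\supp f}Xw(\nu(\xi))
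\end{align*}
for all $f$ and all $w$ supported in the ball $B_R$. The local Mizohata--Takeuchi conjecture is the bound $\Cc_\Sigma(R)\lesssim_\varepsilon R^\varepsilon$. The local Stein conjecture asks for the loss $R^\varepsilon$ with $\int|f(\xi)|^2Xw(\nu(\xi))\dd\sigma$ on the right, so its best constant is at least $\Sc_\Sigma(R)$. For compact $\Sigma$, the trace inequality gives the trivial bound $\Cc_\Sigma(R)\le\Sc_\Sigma(R)\lesssim R$.

\vspace{.3cm}
\noindent\textbf{Failure of the conjectures.} Cairo \cite{Cairo} found a logarithmic loss for every non-flat $C^2$ hypersurface. Bennett, Kova\v c, Nakamura and Oliveira \cite{BKNO} obtained the $d$th power of a logarithm for the paraboloid, in a formulation that uses normal lines. In the other direction, Carbery, Iliopoulou and Wang \cite[Theorem 1.2]{CIW} proved that
\begin{equation}\label{eq:CIW}
\Sc_\Sigma(R)\lesssim_{\Sigma,\varepsilon}R^{1-\frac2{d+2}+\varepsilon}
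\end{equation}
for compact strictly convex $C^2$ hypersurfaces with nonvanishing Gaussian curvature. Cairo and Zhang \cite{CZ} showed that this exponent is attained by suitably perturbed $C^2$ hypersurfaces; see also \cite{Fenves}.

The first power loss for prescribed surfaces is due to Cairo, Gottlieb Fenves, Kova\v c, Oliveira, Zakharov and Zhang \cite{CFKOZZ}. They prove $\Cc_\Sigma(R)\gtrsim R^{\alpha_\beta}$ for every $C^{2,\beta}$ hypersurface whose second fundamental form is not identically zero. Their exponent is small and does not grow with the dimension; for $C^3$ hypersurfaces they record the value $10^{-5}$. Our first result improves their theorem under the same hypotheses.

\begin{theorem}\label{thm:MT}
There is an absolute constant $C$ with the following property. Let $0<\beta\le1$, and let $\Sigma$ be a $C^{2,\beta}$ hypersurface whose second fundamental form has rank $n\ge1$ at some point. Then for all $R\gg_\Sigma1$,
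\[
\Cc_\Sigma(R)\gtrsim_\Sigma R^{\frac{\beta}{2+\beta}\gamma_n},\qquad
\gamma_n=\max\Bigl\{\frac1{200},\ 1-\frac{C\log 2n}{\sqrt n}\Bigr\}.
\]
\end{theorem}

Thus every $C^3$ hypersurface with some curvature loses at least $R^{1/600}$. The sphere $\mathbb S^d$ and the paraboloid $\mathbb P^d=\{(\eta,|\eta|^2):\eta\in[-1,1]^d\}$ lose $R^{1/3-o(1)}$, where $o(1)\to0$ as $d\to\infty$. For normal lines our lower bound is close to optimal.

\begin{theorem}\label{thm:Stein}
There is an absolute constant $C$ such that, for $\Sigma=\mathbb P^d$ or $\Sigma=\mathbb S^d$ and all $R\ge1$,
\[
\Sc_\Sigma(R)\gtrsim_d R^{1-\frac{C(\log 2d)^2}{d}}.
\]
\end{theorem}

By \eqref{eq:CIW}, the growth exponent of $\Sc_\Sigma$ for these surfaces is therefore $1-d^{-1+o(1)}$. In particular, no loss $R^{\alpha}$ with $\alpha<1$ makes Stein's conjecture true in all dimensions. We do not determine the exact exponent of $\Cc_\Sigma$ or $\Sc_\Sigma$ for the paraboloid or sphere in any dimension, and we do not remove the H\"older hypothesis.

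From \cite{CFKOZZ} we take the use of totally real fields of bounded root discriminant, which goes back to \cite{Alon,BSSZ}, together with the parabolic rescaling and the determinant argument that turns real lines into lines over the field. In place of their additive energy and seed configuration, we work in physical space with the Talbot effect \cite{BK}, a standard source of examples in weighted extension estimates \cite{BBCRV}. We also use the Gaussian lattice sums of Banaszczyk \cite{Ban}, the method of cutting towers of Hajir, Maire and Ramakrishna \cite{HMR}, and the counting behind Gallagher's larger sieve \cite{Gal}. Congruence conditions at many primes appear in related constructions in \cite{BKNO,CMPSY}.

\vspace{.3cm}
\noindent\textbf{Outline of the paper.} Section~\ref{sec:outline} describes the argument informally. Section~\ref{sec:transfer} reduces both theorems to the existence of certain solutions of the Schr\"odinger equation, and Section~\ref{sec:arith} constructs them. The theorems are deduced in Section~\ref{sec:main}. Appendix~\ref{app} contains the facts about fields and lattices that we need.

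\vspace{.3cm}
\noindent\textbf{Notation.} We write $X\lesssim Y$ or $X=O(Y)$ for $X\le CY$, and $X\ll Y$ for $X\le cY$ with $c$ sufficiently small. Subscripts list the parameters on which the constants may depend. The cardinality of $A$ is $\#A$, and $\B(r)$ is the closed Euclidean ball of radius $r$ about $0$ in $\R^k$.

\section{Outline of the argument}\label{sec:outline}

Step (1) is analytic and Step (2) sets up the arithmetic. Step (3) gives the exponent $1/200$, and Steps (4)--(5) give the exponents close to $1$.

\begin{enumerate}[label=(\arabic*),itemsep=.2cm]
\item \underline{\textit{Reduction to time slices.}} We look for a Schr\"odinger wave on $\R^m$ which, at each of $M$ times $t\in[-H,H]$, has a fixed proportion of its mass in a set $W_t$. If no line visits more than $L$ of these sets, the loss is $M/L$.

\item \underline{\textit{Talbot images.}} In each coordinate the frequencies are algebraic integers in a field of degree $k\sim_m\log H$. At suitable times the wave is a comb. The amplitudes of its teeth solve a Schr\"odinger equation modulo a prime $p$, with initial data of our choice.

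\item \underline{\textit{The prime $2$.}} Squaring is additive modulo $2$. Hence, for $p=2$ and constant data, the comb is simply translated, by a kind of square root of the time. A line can follow this motion at only $2^{k/2}$ of $2^k$ times.

\item \underline{\textit{One prime for each coordinate.}} For large $m$ we use $m$ different primes and random data. The amplitude is then a product of $J\approx mk/\log m$ independent factors, and almost all the mass lies on an exponentially small fraction of the teeth. All coordinates use the same times, so we pay for restricting the times only once: $M=Hm^{-O(k)}$.

\item \underline{\textit{Excluding lines.}} Two different times are congruent modulo few of the prime ideals involved. A given line therefore meets $s$ of the sets $W_t$ at prescribed times with probability $e^{-csJ}$. A union bound allows $\log H\approx k\sqrt m$ for arbitrary lines, and $\log H\approx km/\log m$ for normal lines.
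\end{enumerate}

\section{A transfer argument}\label{sec:transfer}

For compactly supported $g\in L^2(\R^m)$, let
\[
Sg(x,t)=\int_{\R^m}g(\eta)e(x\cdot\eta+t|\eta|^2)\dd\eta,\qquad\text{and put}\qquad \theta_m=\tfrac1{32}(50m)^{-m}.
\]

\begin{defn}
An \emph{$(H,M)$-configuration} in $\R^m$ consists of a function $g$ supported in $[-1,1]^m$ with $\|g\|_2\le1$, a set $\Tc\subseteq[-H,H]$ with $\#\Tc=M$, and Borel sets $W_t\subseteq[-2H,2H]^m$ for $t\in\Tc$, such that
\begin{equation}\label{eq:mass}
\sum_{t\in\Tc}\int_{W_t}|Sg(x,t)|^2\dd x\ge\theta_mM.
\end{equation}
\end{defn}

If the phase $t|\eta|^2$ is changed by at most $\delta$ on $\supp g$, then $Sg(\cdot,t)$ changes by at most $2\pi\delta$ in $L^2$, by Plancherel's theorem. By the triangle inequality in $\ell^2(\Tc;L^2)$, the bound \eqref{eq:mass} survives such changes, with $\theta_m/4$ in place of $\theta_m$, when $\delta\ll_m1$. We call this \emph{stability}.

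\begin{prop}\label{prop:transfer1}
Let $\Sigma\subseteq\R^{d+1}$ be a $C^{2,\beta}$ hypersurface whose second fundamental form at some point is definite on a subspace of dimension $m$. Suppose that $H\gg_\Sigma1$ and that an $(H,M)$-configuration in $\R^m$ satisfies
\begin{equation}\label{eq:lines}
\#\{t\in\Tc:x+tv\in W_t\}\le L\qquad\text{for all }x,v\in\R^m.
\end{equation}
Then $\Cc_\Sigma(\kappa H^{1+2/\beta})\gtrsim_\Sigma M/L$, where $\kappa$ depends only on $\Sigma$.
\end{prop}

\begin{proof}
Constants may depend on $\Sigma$. An affine change of variables alters $\Cc_\Sigma(R)$ and $R$ only by constant factors. We may therefore assume that $\Sigma$ contains the graph of
\[
\phi(\xi)=|\xi'|^2+Q(\xi'')+O(|\xi|^{2+\beta}),\qquad \xi=(\xi',\xi'')\in\R^m\times\R^{d-m},
\]
near $0$, where $Q$ is a quadratic form. We absorb the Jacobian of the graph into $f$.

Let $0<c\ll1$ and $h=cH^{-1/\beta}$. Let $g''$ be the $L^2$-normalised indicator of $[-1/H,1/H]^{d-m}$. Put $\widetilde g=g\otimes g''$, $\widetilde W_t=W_t\times[-H,H]^{d-m}$ and
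\[
u(x,t)=\int\widetilde g(\eta)e\bigl(x\cdot\eta+th^{-2}\phi(h\eta)\bigr)\dd\eta .
\]
A fixed proportion of the $L^2$ mass of $\widehat{g''}$ lies in $[-H,H]^{d-m}$. For $t\in\Tc$, $|t'-t|\le c$ and $\eta\in\supp\widetilde g$ we have
\[
\bigl|t'h^{-2}\phi(h\eta)-t|\eta'|^2\bigr|\lesssim H(h^\beta+H^{-2})+c\lesssim c^\beta+H^{-1}.
\]
Fix $c$ small enough for the stability argument to apply. Then
\[
\iint|u|^2\widetilde w\gtrsim M,\qquad\text{where}\quad \widetilde w(x,t')=\sum_{t\in\Tc}\ind_{\widetilde W_t}(x)\ind_{\{|t'-t|\le c\}}.
\]
By \eqref{eq:lines} with $v=0$, we have $\widetilde w\le L$. For arbitrary $x,v$, \eqref{eq:lines} gives
\[
\int\widetilde w(x+t'v,t')\dd t'=\int_{-c}^c\#\{t\in\Tc:(x+\lambda v)+tv\in\widetilde W_t\}\dd\lambda\le2cL.
\]

Now put $f(\xi)=h^{-d/2}\widetilde g(\xi/h)$ and $w(x,t)=\widetilde w(hx,h^2t)$. Then $\|f\|_2\lesssim1$ and $\int|\Ec_\Sigma f|^2w\gtrsim h^{-2}M$. The weight is supported where $|x|\lesssim H/h$ and $|t|\lesssim H/h^2\lesssim H^{1+2/\beta}$. On a line within angle $\pi/4$ of the $t$-axis, the integral of $w$ is $O(h^{-2}L)$ by the last display. Any other line meets $\supp w$ in length $O(H/h)$, and $H/h\le h^{-2}$ because $\beta\le1$. Hence $Xw\lesssim h^{-2}L$ in all directions.
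\end{proof}

\begin{prop}\label{prop:transfer2}
Suppose that $m\ge2$, $H\ge1$, and that an $(H,M)$-configuration in $\R^m$ has $\supp g\subseteq[1/8,1]^m$ and satisfies
\begin{equation}\label{eq:normal}
\sum_{t\in\Tc}\int_\R\ind_{W_t}(x+\lambda\eta)\dd\lambda\le L\qquad\text{for all }x\in\R^m,\ \eta\in\supp g.
\end{equation}
Then $\Sc_\Sigma(\kappa H)\gtrsim_m M/L$ for $\Sigma=\mathbb P^m$ and for $\Sigma=\mathbb S^{m-1}$, where $\kappa$ depends only on $m$.
\end{prop}

\begin{proof}
Let $w_0=\sum_t\ind_{W_t}$. Integrating over a short interval about each $t\in\Tc$ and using stability, we get
\begin{equation}\label{eq:static}
\int_{-2H}^{2H}\int|Sg(x,t)|^2w_0(x)\dd x\dd t\gtrsim_mM.
\end{equation}
The normal to $\mathbb P^m$ above $\eta$ is parallel to $(-2\eta,1)$. So the weight $w_0(x)\ind_{\{|t|\le2H\}}$ proves the claim for the paraboloid.

For the sphere, put $g_\rho(\omega)=g(\rho\omega)$, which vanishes unless $\rho\sim_m1$. In polar coordinates,
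\[
Sg(x,t)=\int e(t\rho^2)\rho^{m-1}\Ec_{\mathbb S^{m-1}}g_\rho(\rho x)\dd\rho .
\]
By Plancherel's theorem in $t$, the left side of \eqref{eq:static} is
\[
\lesssim_m\iint|\Ec_{\mathbb S^{m-1}}g_\rho(x)|^2w_0(x/\rho)\dd x\dd\rho
\lesssim_m\Sc_{\mathbb S^{m-1}}(\kappa H)\,L\int\|g_\rho\|_2^2\dd\rho .
\]
Here we used \eqref{eq:normal} and the fact that the normal at $\omega$ is $\omega$. The last integral is $O_m(1)$.
\end{proof}

\section{Arithmetic constructions}\label{sec:arith}

This section proves the following two propositions.

\begin{prop}\label{prop:two}
For every sufficiently large power of two $k$, there is an $(e^{34k},2^k)$-configuration in $\R$ satisfying \eqref{eq:lines} with $L=2^{k/2}$.
\end{prop}

\begin{prop}\label{prop:many}
There is an absolute constant $C$ such that, for $m\ge C$ and $H\gg_m1$, there are $(H,M)$-configurations in $\R^m$ of the following two kinds:
\begin{enumerate}[label=(\roman*)]
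\item one satisfying \eqref{eq:lines}, with $M/L\gtrsim_mH^{1-C(\log m)/\sqrt m}$;
\item one satisfying the hypotheses of Proposition~\ref{prop:transfer2}, with $M/L\gtrsim_mH^{1-C(\log m)^2/m}$.
\end{enumerate}
\end{prop}

\subsection{Talbot images}\label{sec:talbot}

Let $K$ be a totally real field of degree $k$ and root discriminant at most $D$. As in Appendix~\ref{app}, we regard $K$ as a subset of $\R^k$ with coordinates $\sigma_1,\dots,\sigma_k$. Its ring of integers is $\Oc$, and the dual lattice is $\Oc^\vee$. Give $\TK=\R^k/\Oc^\vee$ its Haar probability measure. The characters of $\TK$ are $\zeta\mapsto e(\zeta\cdot\xi)$ with $\xi\in\Oc$.

Fix $m$, primes $p_1,\dots,p_m$ and a number $N\ge20mD\max_jp_j$. We always take $k$ large in terms of these parameters, and $o(1)$ refers to $k\to\infty$. Let $H\ge N^{2k}$, and put
\[
T=64kN^2,\qquad \mu_j=(Tp_j)^{-1/2},\qquad \ell=\frac1{100mH},\qquad r=\frac{2m\sqrt k}{N}.
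\]
We have $\mu_j\le r$. By \eqref{eq:short},
\begin{equation}\label{eq:sep}
\text{distinct points of }p_j^{-1}\Oc^\vee\text{ are at distance at least }10r.
\end{equation}
Let $A=\Oc\cap\B(N\sqrt k)$. Let $\Phi$ be the positive multiple of $e^{-\pi|\xi|^2/N^2}$ with $\sum_{\xi\in A}\Phi(\xi)^2=1$. We first show that a Gaussian sum with a small chirp is concentrated near the origin of $\TK$.

\begin{lemma}\label{lem:local}
Let $\alpha\in\R^k$ satisfy $|\alpha|^2\le k/(4N^4)$, and put
\[
\Theta(\zeta)=\sum_{\xi\in A}\Phi(\xi)\,e\Bigl(\zeta\cdot\xi-\sum_i\alpha_i\sigma_i(\xi)^2\Bigr).
\]
Then $\|\Theta\|_{L^2(\TK\setminus\B(r))}\le1/(4m)$.
\end{lemma}

\begin{proof}
Put $\gamma(\xi)=e^{-\pi|\xi|^2/N^2}e(-\sum_i\alpha_i\sigma_i(\xi)^2)$ and $Q=\sum_{\xi\in\Oc}|\gamma(\xi)|^2$. By Lemma~\ref{lem:gauss}(a),
\[
\sum_{\xi\in\Oc\setminus A}|\gamma(\xi)|^2\le e^{-\pi k}\sum_{\xi\in\Oc}e^{-\pi|\xi|^2/N^2}\le(\sqrt2e^{-\pi})^kQ.
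\]
So $\Theta$ is within $o(1)$ in $L^2$ of $Q^{-1/2}\sum_{\xi\in\Oc}\gamma(\xi)e(\zeta\cdot\xi)$. By Poisson summation this function is $Q^{-1/2}\Per\Gamma$. Here $\Gamma$ is the inverse Fourier transform of $\gamma$, $V$ is the covolume of $\Oc$, and $\Per\Gamma=V^{-1}\sum_{y\in\Oc^\vee}\Gamma(\cdot+y)$. Lemma~\ref{lem:gauss}(a) also gives $Q\ge V^{-1}\|\Gamma\|_2^2$.

Put $b_i=N^{-2}+4N^2\alpha_i^2$ and $\|\zeta\|_b^2=\sum_i\sigma_i(\zeta)^2/b_i$. Then $\sum_ib_i\le2k/N^2$, and evaluating the Gaussian integral gives
\[
|\Gamma(\zeta)|^2=\|\Gamma\|_2^2\prod_i(2/b_i)^{1/2}\cdot e^{-2\pi\|\zeta\|_b^2}.
\]
For nonzero $y\in\Oc^\vee$, \eqref{eq:norm} and the AM--GM inequality give $\|y\|_b^2\ge kN^2/(2D^2)>4k$. Hence the ellipsoid $E=\{\|\zeta\|_b^2\le k\}$ injects into $\TK$. By Chebyshev's inequality,
\[
\|\Per(\Gamma\ind_{E\setminus\B(r)})\|_2^2=V^{-1}\int_{E\setminus\B(r)}|\Gamma|^2\le Q\,\frac{\sum_ib_i}{4\pi r^2}\le\frac Q{25m^2}.
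\]
Lemma~\ref{lem:gauss}(b) gives $\sum_ye^{-\pi\|\zeta+y\|_b^2}\le2$ for all $\zeta$. So by Cauchy--Schwarz,
\[
\|\Per(\Gamma\ind_{E^c})\|_2^2\le\frac2V\int_{E^c}|\Gamma|^2e^{\pi\|\zeta\|_b^2}\dd\zeta
\le2Q\,2^{k/2}\int_{|\zeta|^2>k}e^{-\pi|\zeta|^2}\dd\zeta\le2Q\,(2e^{-\pi/2})^k,
\]
which is $o(Q)$. The remaining piece $\Per(\Gamma\ind_{E\cap\B(r)})$ is supported in $\B(r)$.
\end{proof}

Given functions $G_j\colon\Oc/p_j\Oc\to\{|\cdot|=1\}$ and $z=(z_1,\dots,z_m)\in\TK^m$, define
\begin{equation}\label{eq:g}
g=g_1\otimes\dots\otimes g_m,\qquad
g_j=\ell^{-1/2}\sum_{\xi\in A}\Phi(\xi)G_j(\xi)e(z_j\cdot\xi)\,\ind_{\mu_j\sigma_1(\xi)+[0,\ell]}.
\end{equation}
By \eqref{eq:first}, the numbers $\sigma_1(\xi)$ with $\xi\in A$ are $(2N)^{-k}$-separated. The intervals in \eqref{eq:g} are therefore disjoint, and $\|g\|_2=1$. Since $|\mu_j\sigma_1(\xi)|\le1/8$, we have $\supp g\subseteq[-1/8,1/4]^m$.

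For $\tau\in\Oc^\vee$ put $t(\tau)=T\sigma_1(\tau)$. We call $\tau$ \emph{admissible} if
\[
|t(\tau)|\le H\qquad\text{and}\qquad\sum_{i\ge2}\sigma_i(\tau)^2\le kN^{-4}.
\]
A \emph{label} is an element $y=(y_1,\dots,y_m)$ of $\prod_j\Oc^\vee/p_j\Oc^\vee$. Put
\[
U_j(y_j,\tau)=p_j^{-k/2}\sum_{\xi\in\Oc/p_j\Oc}G_j(\xi)\,e\Bigl(\frac{\Tr(\tau\xi^2+y_j\xi)}{p_j}\Bigr),\qquad
\pi_\tau(\{y\})=\prod_j p_j^{-k}|U_j(y_j,\tau)|^2 .
\]
By Parseval's identity, $\pi_\tau$ is a probability measure on labels. We say that $x\in[-H,H]^m$ \emph{has label} $y$ if
\[
z_j+\mu_jx_j\ebf_1\in y_j/p_j+\B(r)\quad\text{in }\TK,\qquad\text{for every }j.
\]
For a set $Y$ of labels, let $W(Y)$ be the set of points that have a label in $Y$.

\begin{lemma}\label{lem:talbot}
Let $\tau$ be admissible, and let $Y$ be a set of labels with $\pi_\tau(Y)\ge1/2$. If $z$ is uniformly distributed in $\TK^m$, then
\[
\E_z\int_{W(Y)}|Sg(x,t(\tau))|^2\dd x\ge2\theta_m.
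\]
\end{lemma}

\begin{proof}
Let $\Theta_j$ be the function in Lemma~\ref{lem:local} with $\alpha_1=0$ and $\alpha_i=\sigma_i(\tau)/p_j$ for $i\ge2$. Consider the operator
\[
\mathcal M_j\Theta(\zeta)=p_j^{-k/2}\sum_{y_j}U_j(y_j,\tau)\,\Theta(\zeta-y_j/p_j).
\]
It multiplies the Fourier coefficient at $\xi$ by $G_j(\xi)e(\Tr(\tau\xi^2)/p_j)$. Hence it is unitary on $L^2(\TK)$, and
\[
\Psi_j(\zeta):=\mathcal M_j\Theta_j(\zeta)=\sum_{\xi\in A}\Phi(\xi)G_j(\xi)\,e\bigl(\sigma_1(\tau\xi^2)/p_j+\zeta\cdot\xi\bigr).
\]
Put $\Psi=\bigotimes_j\Psi_j$ and $\Psi^\circ=\bigotimes_j\mathcal M_j(\Theta_j\ind_{\B(r)})$. Lemma~\ref{lem:local} and telescoping give $\|\Psi-\Psi^\circ\|_2\le1/4$. Let $\Omega=\bigcup_{y\in Y}\prod_j(y_j/p_j+\B(r))$. By \eqref{eq:sep},
\[
\|\Psi^\circ\|_{L^2(\Omega)}^2=\pi_\tau(Y)\prod_j\|\Theta_j\ind_{\B(r)}\|_2^2\ge\frac12\Bigl(1-\frac1{16m^2}\Bigr)^m\ge\frac{15}{32}.
\]

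Fix $x\in[-H,H]^m$, and write $\zeta_j=z_j+\mu_jx_j\ebf_1$. Then $\zeta$ is uniformly distributed, and $x\in W(Y)$ exactly when $\zeta\in\Omega$. Note that $t(\tau)(\mu_j\sigma_1(\xi))^2=\sigma_1(\tau\xi^2)/p_j$. On each cube of side $\ell$ in $\supp g$, the phase $x\cdot\eta+t(\tau)|\eta|^2$ varies by at most $2mH\ell=1/50$. It follows that $\ell^{-m/2}Sg(x,t(\tau))$, as a function of $\zeta$, is obtained from $\Psi$ by multiplying each Fourier coefficient by a number within $2\pi/50<1/7$ of $1$. Its norm in $L^2(\Omega)$ is thus at least
\[
\sqrt{15/32}-1/4-1/7>1/4.
\]
Integration in $x$ gives the lower bound $(2H\ell)^m/16=2\theta_m$.
\end{proof}

\subsection{The prime \texorpdfstring{$2$}{2}}

We take $K\ni\sqrt2$ from Lemma~\ref{lem:martinet}, together with
\[
D=1059,\qquad m=1,\qquad p_1=2,\qquad G_1=1,\qquad N=21D^2,\qquad H=e^{34k}.
\]
Note that $\log N^2<33.96$. The local obstruction to lines is the following.

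\begin{lemma}\label{lem:image}
For every $u\in K$, the set $I=\{\xi^2+u\xi:\xi\in\Oc,\ u\xi\in\Oc\}$ occupies at least $2^{k/2}$ classes modulo $2\Oc$.
\end{lemma}

\begin{proof}
By the Chinese remainder theorem, the image of $I$ is the product of the corresponding local images at the primes $\pf\mid2$. Let $\pf$ have norm $q$ and ramification index $e$. Since $\sqrt2\in K$, the index $e$ is even. As $\prod_{\pf\mid2}q^e=2^k$, it suffices to show that the local image in $\Oc_\pf/\pf^e$ has at least $q^{e/2}$ elements.

Suppose that $u\notin\Oc_\pf$. Writing $\xi=\zeta/u$ with $\zeta\in\Oc_\pf$, we obtain the map $\zeta\mapsto\zeta(1+\zeta/u^2)$. It is additive modulo $2$, and it has trivial kernel because the second factor is a unit. So it is onto.

Suppose that $u\in\Oc_\pf$ has valuation $c$. The map $\xi\mapsto\xi(\xi+u)$ is additive modulo $2$, so we need only bound its kernel by $q^{e/2}$. If $c\ge e/2$, the kernel is contained in $\pf^{e/2}/\pf^e$. If $c<e/2$, one of $\xi$ and $\xi+u$ has valuation at most $c$. For $\xi$ in the kernel, the other then lies in $\pf^{e-c}$. So the kernel has at most $2q^c\le q^{e/2}$ elements.
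\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:two}]
Let $\delta=\operatorname{diag}(N^{-2(k-1)},N^2,\dots,N^2)$, so that $\det\delta=1$. The dual of the lattice $2\delta\Oc^\vee$ is $\frac12\delta^{-1}\Oc$, whose nonzero vectors have length at least $\sqrt k/2$ by \eqref{eq:short}. By Lemma~\ref{lem:gauss}(c), each of the $2^k$ classes of $\Oc^\vee/2\Oc^\vee$ has a representative $\tau$ with $|\delta\tau|\le\sqrt k$. These representatives are admissible, because $|t(\tau)|\le64k^{3/2}N^{2k}\le H$. Let $\Tc$ consist of the corresponding times.

The function $\xi\mapsto e(\Tr(\tau\xi^2)/2)$ is a character of $\Oc/2\Oc$. Hence $\pi_\tau$ is the point mass at the unique label $y=y(\tau)$ such that
\begin{equation}\label{eq:root}
\Tr(\tau\xi^2+y\xi)\in2\Z\qquad\text{for all }\xi\in\Oc.
\end{equation}
Put $W_{t(\tau)}=W(\{y(\tau)\})$. By Lemma~\ref{lem:talbot}, we may fix $z$ so that \eqref{eq:mass} holds. Lift $z$ to $\R^k$.

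Fix $x,v\in\R$. Whenever $x+t(\tau)v\in W_{t(\tau)}$, there is $y\in\Oc^\vee$ satisfying \eqref{eq:root} and
\[
y=2z+2\mu_1\bigl(x+T\sigma_1(\tau)v\bigr)\ebf_1+\epsilon,\qquad|\epsilon|\le2r=4\sqrt k/N.
\]
Call $(\tau,y)$ a \emph{hit}. For three hits $(\tau_b,y_b)$, let $\Delta\in K$ be the determinant with rows $(1,\tau_b,y_b)$. For each $i$, the number $\sigma_i(y_b-\epsilon_b)$ is an affine function of $\sigma_i(\tau_b)$. We may therefore replace $y_b$ by $\epsilon_b$ when computing $\sigma_i(\Delta)$. Hadamard's inequality and Cauchy--Schwarz give
\[
\sum_i\delta_{ii}|\sigma_i(\Delta)|\le\sqrt3\Bigl(\sum_b|\delta\tau_b|^2\Bigr)^{1/2}\Bigl(\sum_b|\epsilon_b|^2\Bigr)^{1/2}\le\frac{12\sqrt3\,k}N<\frac k{D^2}.
\]
So $|\Nm\Delta|<D^{-2k}$ by the AM--GM inequality. Since $\Delta$ lies in the fractional ideal $(\Oc^\vee)^2$, \eqref{eq:norm} forces $\Delta=0$.

Thus, if there are at least two hits, they all lie on one line in $K^2$, of some slope $u\in K$. The difference of two hits has the form $(\tau,u\tau)$ and satisfies \eqref{eq:root}. Consequently $\Tr(\tau\iota)\in2\Z$ for every $\iota$ in the set $I$ of Lemma~\ref{lem:image}. The trace pairing between $\Oc^\vee/2\Oc^\vee$ and $\Oc/2\Oc$ is perfect, so at most $2^k/2^{k/2}$ classes $\tau$ have this property. Our representatives lie in distinct classes, and \eqref{eq:lines} follows.
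\end{proof}

\subsection{Many primes}\label{sec:many}

From now on $m$ is larger than a suitable absolute constant. Choose distinct primes $p_1,\dots,p_m\in[m^4,2m^4]$, and put $N=m^{12}$. Let $F$ be the least power of two with $3^F\ge5m$, so that $F\le3\log m$. For a large power of two $k$, let $K$ and $D$ be given by Lemma~\ref{lem:tower}. Assume that $H\ge N^{3k}$.

Some translate of the box $[0,H/T]\times[0,N^{-2}]^{k-1}$ contains at least $HT^{-1}N^{-2(k-1)}D^{-k/2}$ points of $\Oc$, by averaging. Subtracting one of them, we obtain
\begin{equation}\label{eq:M}
M=\lceil HN^{-3k}\rceil\le H
\end{equation}
admissible elements $\tau\in\Oc$, any two of which satisfy $|\Nm(\tau-\tau')|\le H$. Let $\Tc$ be the set of their times. In the rest of this section, $\tau$ denotes one of these elements.

The primes of $K$ above $p_j$ are unramified and have a common residue degree dividing $F$. Grouping them, we write $p_j\Oc$ as a product of $k/F$ pairwise coprime squarefree ideals $\qf$ of norm $p_j^F$. As $j$ varies there are
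\[
J=mk/F\ge mk/(3\log m)
\]
such ideals. Decompose $\Oc/p_j\Oc=\bigoplus_{\qf\mid p_j}\Rc_\qf$ with $\Rc_\qf\cong\Oc/\qf$. Let the numbers $G_\qf(\xi)$, for all $\qf$ and all $\xi\in\Rc_\qf$, be independent and uniform on the unit circle, and let $z$ be uniform and independent of them. Put $G_j(\sum_\qf\xi_\qf)=\prod_{\qf\mid p_j}G_\qf(\xi_\qf)$. Then $U_j=\prod_{\qf\mid p_j}U_\qf$, where
\[
U_\qf(y,\tau)=p_j^{-F/2}\sum_{\xi\in\Rc_\qf}G_\qf(\xi)\,e\bigl(\Tr(\tau\xi^2+y_j\xi)/p_j\bigr).
\]
We select the labels at which these factors are unusually large:
\[
Y_\tau=\Bigl\{y:\sum_\qf\min\{|U_\qf(y,\tau)|^2,10\}\ge\tfrac32J\Bigr\},\qquad W_{t(\tau)}=W(Y_\tau).
\]

\begin{lemma}\label{lem:bright}
Every event of probability $1-o(1)$ contains an outcome $(G,z)$ for which the left side of \eqref{eq:mass} is at least $\frac32\theta_mM$.
\end{lemma}

\begin{proof}
Fix $y$ and $\tau$. The $U_\qf$ are independent, with $\E|U_\qf|^2=1$, $\E|U_\qf|^4=2-p_j^{-F}$ and $\E|U_\qf|^6\le6$. Consider the probability measure with density $\prod_\qf|U_\qf|^2$. Under it, the variables $\min\{|U_\qf|^2,10\}$ are still independent. Since $x\min\{x,10\}\ge x^2-x^3/40$ for $x\ge0$, each has mean at least $2-p_j^{-F}-6/40\ge7/4$. Chebyshev's inequality now gives
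\[
\E\Bigl[\ind_{\{y\notin Y_\tau\}}\prod_\qf|U_\qf(y,\tau)|^2\Bigr]\le\frac{1600}J .
\]
Averaging over $y$ shows that $\E[1-\pi_\tau(Y_\tau)]\le1600/J$. So $\pi_\tau(Y_\tau)\ge1/2$ with probability $1-o(1)$. By Lemma~\ref{lem:talbot}, the left side of \eqref{eq:mass} has expectation at least $(2-o(1))\theta_mM$. It never exceeds $M$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:rare}
Suppose that $s\le m^2/100$ and $s\log H\le\frac15mk\log m$. For distinct $\tau_1,\dots,\tau_s$ and any labels $y^1,\dots,y^s$,
\[
\Pr\bigl(y^b\in Y_{\tau_b}\text{ for all }b\bigr)\le e^{-sJ/60}\le\exp\Bigl(-\frac{smk}{180\log m}\Bigr).
\]
\end{lemma}

\begin{proof}
Call a pair $(b,\qf)$ \emph{new} if $\tau_b\not\equiv\tau_{b'}\pmod\qf$ for all $b'<b$. A difference $\tau_b-\tau_{b'}$ has norm at most $H$ in absolute value, so it lies in at most $\log H/(4F\log m)$ of the ideals $\qf$. The number of pairs that are not new is therefore at most
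\[
\frac{s^2}2\cdot\frac{\log H}{4F\log m}\le\frac{sJ}{40}.
\]
Each contributes at most $10$ to the sums defining the $Y_{\tau_b}$. So the event in question implies
\begin{equation}\label{eq:new}
\sum_{(b,\qf)\text{ new}}|U_\qf(y^b,\tau_b)|^2\ge\tfrac54sJ.
\end{equation}

Fix $\qf\mid p_j$. The vector of the $U_\qf(y^b,\tau_b)$ with $(b,\qf)$ new is $\mathsf AG_\qf$, for a deterministic matrix $\mathsf A$ with at most $s$ rows. The matrix $\mathsf A\mathsf A^*$ has unit diagonal. An off-diagonal entry is a product of normalised quadratic character sums over the fields $\Oc/\pf$, $\pf\mid\qf$. In at least one factor the leading coefficient $\tau_b-\tau_{b'}$ is nonzero. As $p_j$ is odd and unramified, this factor is a Gauss sum of modulus $(\Nm\pf)^{-1/2}\le m^{-2}$. Hence $\|\mathsf A\mathsf A^*\|\le1.01$.

Let $\chi$ be a standard complex Gaussian vector, so that $\E e^{2\operatorname{Re}\langle v,\chi\rangle}=e^{|v|^2}$. For the vector $G_\qf$, expanding in power series gives $\E e^{2\operatorname{Re}\langle G_\qf,v\rangle}\le e^{|v|^2}$. With $\lambda=1/10$, it follows that
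\[
\E e^{\lambda|\mathsf AG_\qf|^2}=\E e^{2\sqrt\lambda\operatorname{Re}\langle G_\qf,\mathsf A^*\chi\rangle}\le\E e^{\lambda|\mathsf A^*\chi|^2}=\det(1-\lambda\mathsf A\mathsf A^*)^{-1}\le(0.899)^{-s}\le e^{0.107s}.
\]
Different $\qf$ are independent. By Markov's inequality, \eqref{eq:new} has probability at most $e^{(0.107-0.125)sJ}\le e^{-sJ/60}$.
\end{proof}

\subsection{Arbitrary lines}

\begin{proof}[Proof of Proposition~\ref{prop:many}(i)]
Let $k$ be the least power of two with $\log H\le10^{-3}k\sqrt m$, and put $s=\lceil\sqrt m\log m\rceil\le m$. Then
\[
N^{3k}=m^{36k}\le H^{O((\log m)/\sqrt m)}\le H,
\]
so Section~\ref{sec:many} applies. The hypotheses of Lemma~\ref{lem:rare} hold as well.

Condition on $z$. Suppose that a line $x+tv$ meets $W_t$ at times $t_1<\dots<t_s$, in points with labels $y^1,\dots,y^s$. Round its positions at $t_1$ and $t_s$ to the nearest points of $\Z^m$, and join these by a new line. At each $t_b$, the coordinates of the two lines differ by at most $1/2$. The associated points of $\TK$ then differ by at most $\mu_j\le r$. By \eqref{eq:sep}, the labels $y^b$ are determined by the times and the two rounded points.

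So only $M^s(3H)^{2m}\le H^{4m}\le\exp(0.004\,km^{3/2})$ sequences $(t_b,y^b)_{b\le s}$ can arise, and the list of them does not depend on $G$. By Lemma~\ref{lem:rare}, each satisfies $y^b\in Y_{\tau_b}$ for all $b$ with probability at most $\exp(-km^{3/2}/180)$. Hence \eqref{eq:lines} holds with $L=s$ with probability $1-o(1)$. Lemma~\ref{lem:bright} and \eqref{eq:M} complete the proof.
\end{proof}

\subsection{Normal lines}

Far fewer lines need to be excluded here, so we can take $H$ larger. Let $k$ be the least power of two with $\log H\le10^{-5}km/\log m$, and put $s=\lceil10^4(\log m)^2\rceil$. Then
\begin{equation}\label{eq:cost}
m^{k}\le H^{O((\log m)^2/m)},
\end{equation}
so again $H\ge N^{3k}$. The hypotheses of Lemma~\ref{lem:rare} also hold.

We shall translate the frequencies by a vector $a\in[1/4,1/2]^m$. The translate $g(\cdot-a)$ is supported in $[1/8,1]^m$, and $|S[g(\cdot-a)](x,t)|=|Sg(x+2ta,t)|$. Accordingly we put
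\[
W_t^a=W_t-2ta\subseteq[-2H,2H]^m.
\]
The support of $g(\cdot-a)$ is the union of the cubes $\eta^\xi+[0,\ell]^m$ for $\xi\in A^m$, where $\eta_j^\xi=a_j+\mu_j\sigma_1(\xi_j)$. Suppose that $\eta$ lies in the cube of $\xi$, and that $x$ and $x+\lambda\eta$ lie in $[-2H,2H]^m$. Then $|\lambda|\le32H$, and the integer $\lambda'$ nearest to $\lambda$ satisfies
\begin{equation}\label{eq:round}
|\lambda'|\le33H,\qquad\mu_j|\lambda\eta_j-\lambda'\eta_j^\xi|\le\mu_j(\tfrac12+33H\ell)\le r.
\end{equation}

\begin{lemma}\label{lem:boost}
There are $a\in[1/4,1/2]^m$ and $A_0\subseteq A^m$, independent of $G$ and $z$, such that
\[
\sum_{\xi\in A_0}\prod_j\Phi(\xi_j)^2=o(1)
\]
and the following holds. If $\eta$ lies in the cube of some $\xi\notin A_0$, then for all $x$ and $t$ the set $\{\lambda:x+\lambda\eta\in W_t^a\}$ has diameter at most $e^k+1$.
\end{lemma}

\begin{proof}
Let $E_j=\{u\in\R:\mu_ju\ebf_1\in p_j^{-1}\Oc^\vee+\B(3r)\}$. Let $A_0$ be the set of $\xi$ for which some integer $\lambda'$ with $e^k\le|\lambda'|\le33H$ satisfies $\lambda'\eta_j^\xi\in E_j$ for all $j$. If two points of $W_t^a$ differ by $\lambda\eta$, then $\mu_j\lambda\eta_j\ebf_1\in p_j^{-1}\Oc^\vee+\B(2r)$ for all $j$. So the diameter bound follows from \eqref{eq:round}.

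The set $E_j$ is covered by intervals of length $6r/\mu_j=O_m(k)$. Their centres are the numbers $\sigma_1(y)/(p_j\mu_j)$, where $y\in\Oc^\vee$ and $\sum_{i\ge2}\sigma_i(y)^2\le(3rp_j)^2$. Since $6rp_j\le\sqrt k/(3D)$, \eqref{eq:norm} and \eqref{eq:first} show that two distinct such $y,y'$ have $|\sigma_1(y-y')|\ge3^{k-1}/(2D)$. The centres are therefore $e^k$-separated.

Choose $a$ uniformly at random. For fixed $\xi$ and $\lambda'$, the numbers $\lambda'\eta^\xi_j$ are independent and uniform on intervals of length at least $e^k/4$. Hence
\[
\Pr(\xi\in A_0)\lesssim_mH(ke^{-k})^m=o(1),
\]
as $H\le e^{km/2}$. Averaging over $\xi$ with the weights $\prod_j\Phi(\xi_j)^2$ gives a suitable $a$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:many}(ii)]
Fix $a$ and $A_0$ as in Lemma~\ref{lem:boost}. The points of $\Oc$ are $\sqrt k$-separated, so $\#A\le(3N)^k$ by comparing volumes. Fix also a maximal $r$-separated subset of $\TK$. It has at most $N^k$ points, since $\TK$ has Euclidean volume at most $1$ and $\B(r/2)$ contains a cube of side $1/N$.

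Let $\eta$ lie in the cube of $\xi$. Suppose that $x+\lambda_b\eta\in W_{t_b}^a$ for $s$ distinct times $t_b$; we may assume that $\lambda_1=0$. Let $y^b$ be the label of $x+\lambda_b\eta+2t_ba$. Choose a point $\zeta_j$ of the separated set within $r$ of $z_j+\mu_jx_j\ebf_1$. By \eqref{eq:round}, the point
\[
\zeta_j+\mu_j(\lambda_b'\eta_j^\xi+2t_ba_j)\ebf_1
\]
lies within $3r$ of $y_j^b/p_j$. By \eqref{eq:sep}, the labels are thus determined by $\xi$, the $\zeta_j$, the $t_b$ and the $\lambda_b'$. The number of possible sequences $(t_b,y^b)_{b\le s}$ is at most
\[
(3N^2)^{km}M^s(67H)^s\le N^{3km}H^{3s}\le\exp(37km\log m).
\]
By Lemma~\ref{lem:rare}, each satisfies $y^b\in Y_{\tau_b}$ for all $b$ with probability at most $\exp(-55km\log m)$. So with probability $1-o(1)$, every line $x+\R\eta$ with $\eta\in\supp g(\cdot-a)$ meets fewer than $s$ of the sets $W_t^a$. Fix an outcome in this event as in Lemma~\ref{lem:bright}.

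Delete from $g(\cdot-a)$ the cubes indexed by $A_0$. This changes the function by $o(1)$ in $L^2$, so \eqref{eq:mass} holds for the new function and the sets $W_t^a$. By Lemma~\ref{lem:boost}, \eqref{eq:normal} holds with $L=s(e^k+1)$. Finally $M/L\gtrsim_mHm^{-37k}$, and we conclude by \eqref{eq:cost}.
\end{proof}

\section{Proofs of Theorems \ref{thm:MT} and \ref{thm:Stein}}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:MT}]
First apply Proposition~\ref{prop:transfer1} with $m=1$. Let $k$ be the largest power of two with $\kappa e^{34k(1+2/\beta)}\le R$. Since $\frac12\log2>\frac{68}{200}$, Proposition~\ref{prop:two} gives
\[
\Cc_\Sigma(R)\gtrsim_\Sigma2^{k/2}\ge(e^{68k})^{1/200}\ge(R/\kappa)^{\frac\beta{2+\beta}\cdot\frac1{200}}.
\]
After enlarging $C$, it remains only to treat large $n$. A quadratic form of rank $n$ is definite on a subspace of dimension $m=\lceil n/2\rceil$. Now apply Propositions~\ref{prop:transfer1} and~\ref{prop:many}(i) with this $m$ and $H=(R/\kappa)^{\beta/(2+\beta)}$.
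\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Stein}]
We have $\Sc_\Sigma(R)\gtrsim_d1$ for $R\ge1$. So, after enlarging $C$, we may assume that $d$ is large and $R\gg_d1$. Apply Propositions~\ref{prop:transfer2} and~\ref{prop:many}(ii) with $H=R/\kappa$, taking $m=d$ for the paraboloid and $m=d+1$ for the sphere.
\end{proof}

The limiting exponent $\beta/(2+\beta)$ is the most that Proposition~\ref{prop:transfer1} can give. Indeed, \eqref{eq:mass}, \eqref{eq:lines} with $v=0$, and Sobolev's inequality in $t$ imply
\[
\theta_mM\le L\int\sup_{|t|\le H}|Sg(x,t)|^2\dd x\lesssim_mLH.
\]
Even on the exact paraboloid, our argument needs the rescaling in that proposition, because it gives no good bound for lines inside a single time slice. We leave open whether the growth exponent of $\Cc_{\mathbb P^d}$ tends to $1$, as that of $\Sc_{\mathbb P^d}$ does.

\appendix
\section{Number fields and lattices}\label{app}

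\noindent\textbf{Norms and duality.} Let $K$ be totally real of degree $k$, with $|\operatorname{disc}K|\le D^k$. We identify $x\in K$ with the vector $(\sigma_1(x),\dots,\sigma_k(x))$ of its real embeddings, and we write $\sigma_i$ also for the $i$th coordinate on $\R^k$. Then $\Tr(xy)=x\cdot y$ and $\Nm x=\prod_i\sigma_i(x)$. The ring of integers $\Oc$ is a lattice of covolume $|\operatorname{disc}K|^{1/2}\in[1,D^{k/2}]$. Its dual $\Oc^\vee\supseteq\Oc$ is the inverse different, a fractional ideal of norm $|\operatorname{disc}K|^{-1}$. With $(\Oc^\vee)^0=\Oc$, we therefore have
\begin{equation}\label{eq:norm}
|\Nm x|\ge D^{-ck}\qquad\text{for }0\ne x\in(\Oc^\vee)^c,\quad c=0,1,2.
\end{equation}
For such $x$ and any positive diagonal matrix $\delta$ of determinant $1$, the AM--GM inequality gives
\begin{equation}\label{eq:short}
|\delta x|\ge D^{-c}\sqrt k.
\end{equation}
It also gives
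\begin{equation}\label{eq:first}
|\Nm x|\le2|\sigma_1(x)|\rho^{k-1}\qquad\text{whenever }\sum_{i\ge2}\sigma_i(x)^2\le k\rho^2.
\end{equation}

\medskip
\noindent\textbf{Gaussian sums.} The following facts come from \cite{Ban}.

\begin{lemma}\label{lem:gauss}
Let $\Lambda\subseteq\R^k$ be a lattice of covolume $V$, and put $\rho_c(\zeta)=\sum_{y\in\Lambda}e^{-\pi|\zeta+y|^2/c^2}$.
\begin{enumerate}[label=(\alph*)]
\item We have $\rho_c(\zeta)\le\rho_c(0)$, $\rho_c(0)\ge c^k/V$, and $\rho_{\lambda c}(0)\le\lambda^k\rho_c(0)$ for $\lambda\ge1$.
\item If all nonzero vectors of $\Lambda$ have length at least $2\sqrt k$, then $\rho_1\le2$.
\item If all nonzero vectors of the dual lattice have length at least $\lambda$, then every point of $\R^k$ is within $k/(2\lambda)$ of $\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is read off from the Poisson formula $\rho_c(\zeta)=c^kV^{-1}\sum_{\xi\in\Lambda^\vee}e^{-\pi c^2|\xi|^2}e(\zeta\cdot\xi)$. For (b), note that $\rho_1(0)-1\le e^{-3\pi k}\rho_2(0)\le(2e^{-3\pi})^k\rho_1(0)$. Part (c) is \cite[Theorem 2.2]{Ban}.
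\end{proof}

\medskip
\noindent\textbf{Towers.} An infinite pro-$2$ group has open normal subgroups of index $2^i$ for every $i$. So an infinite pro-$2$ extension has Galois subextensions of all these degrees.

\begin{lemma}\label{lem:martinet}
For every power of two $k\ge4$, there is a totally real field of degree $k$ that contains $\sqrt2$ and has root discriminant less than $1059$.
\end{lemma}

\begin{proof}
Martinet \cite{Martinet} showed that $\Q(\sqrt2,\sqrt{70035})$ has an infinite, totally real, unramified pro-$2$ extension. Its root discriminant is $4\sqrt{70035}<1059$, and this is unchanged in unramified extensions.
\end{proof}

The next lemma is an instance of the method of \cite{HMR}.

\begin{lemma}\label{lem:tower}
There is an absolute constant $D$ with the following property. Let $p_1,\dots,p_m>41$ be primes, and let $F$ be a power of two with $3^F\ge5m$. For every power of two $k$, there is a totally real Galois field of degree $k$ and root discriminant at most $D$, in which each $p_j$ is unramified with residue degree dividing $F$.
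\end{lemma}

\begin{proof}
Let $\mathcal G$ be the Galois group of the maximal totally real pro-$2$ extension of $\Q$ unramified outside $\{5,13,17,29,37,41\}$, and let $D$ be the product of these primes. The ramification is tame, so every finite subextension has root discriminant at most $D$. The quadratic subfields show that $\mathcal G$ has generator rank $6$. By Shafarevich's bound, its relation rank is at most its generator rank \cite[Chapter 11]{Koch}. These relations have depth at least $2$ in the Zassenhaus filtration.

For each $j$, impose the further relation $\mathrm{Frob}_{p_j}^F=1$, which has depth at least $F$. The Golod--Shafarevich theorem in Vinberg's form (see \cite[Section 1]{HMR}) states that a pro-$2$ group with a minimal set of $d_0$ generators and relations of depths at least $d_1,d_2,\dots$ is infinite if $1-d_0x+\sum_{i\ge1}x^{d_i}<0$ for some $x\in(0,1)$. Here, at $x=1/3$,
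\[
1-6x+6x^2+mx^F\le-\tfrac13+\tfrac15<0.
\]
So the quotient is infinite, and its open normal subgroups give the required fields.
\end{proof}

\section*{Declaration of AI usage}
The arguments and text of this paper were produced by an AI model.

\end{document}
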